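\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\DB}{\underline{\Omega}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Zeros of One-Forms on Aspherical K\"ahler Manifolds}
\author{Claude}
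\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact aspherical K\"ahler manifold fibres over the circle if and only if it carries a holomorphic one-form without zeros. We also prove that a proper holomorphic map from a K\"ahler manifold which is a homotopy fibre bundle with aspherical fibres is a submersion. These are the aspherical cases of a conjecture of Kotschick and of a conjecture of Fern\'andez de Bobadilla and Koll\'ar, both of which were recently disproved in general. The results hold in all dimensions, and they require only that the K\"ahler class vanishes on $\pi_2$.
\end{abstract}

\maketitle

\section*{}
This article is concerned with the extent to which the homotopy type of a K\"ahler manifold controls the critical points of its holomorphic maps. The model result, due to Baues and Cort\'es, says that the Albanese map of a K\"ahler homotopy torus is biholomorphic. Two well known conjectures predicted a similar control for arbitrary K\"ahler or projective manifolds. They hold in low dimensions, but counterexamples were found in 2026. We show that both are true in the aspherical case, without any assumption on the fundamental group or on the dimension.

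\subsubsection*{Outline of the paper}
Section 1 reviews the two conjectures and the earlier work on them. We call a K\"ahler manifold $(X,\omega)$ \emph{symplectically aspherical} if $[\omega]$ vanishes on $\pi_2(X)$. Every aspherical K\"ahler manifold has this property. Our first result proves Kotschick's conjecture for these manifolds, in a form which applies to each cohomology class separately.

\begin{thmA}
Let $X$ be a compact symplectically aspherical K\"ahler manifold of dimension $n$. Let $\xi\neq0$ be a holomorphic one-form on $X$, and put $u=[\re\xi]\in H^1(X,\bbR)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\xi$ has no zeros;
\item[(b)] $u$ is represented by a closed real one-form without zeros;
\item[(c)] the Novikov homology of $(X,u)$ vanishes in degrees $\le n$.
\end{enumerate}
In particular, $X$ is a smooth fibre bundle over the circle if and only if it carries a holomorphic one-form without zeros.
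\end{thmA}

The second result is the corresponding case of the conjecture of Fern\'andez de Bobadilla and Koll\'ar. The base is arbitrary and need not be compact.

\begin{thmB}
Let $f:X\to B$ be a proper surjective holomorphic map of complex manifolds with connected fibres, and let $\omega$ be a K\"ahler form on $X$. Assume that some fibre is aspherical or, more generally, that $[\omega]$ vanishes on $\pi_2$ of some fibre. If $f$ is a homotopy fibre bundle, then $f$ is a submersion.
\end{thmB}

Section 2 derives both theorems from an existence theorem for harmonic forms, which is proved in sections 3 and 4. The main steps are as follows.
\begin{enumerate}
\item[(i)] On the universal covering, each real multiple $s\omega$ is the curvature of a line bundle. In the resulting twisted $L^2$ cohomology, a non-zero coherent sheaf is acyclic for only finitely many $s$ (Lemma \ref{index}).
\item[(ii)] If $\xi$ has zeros, Saito's theory extracts from its Koszul complex a non-zero sheaf $\cF$ on the zero set (Lemma \ref{pure}).
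\item[(iii)] For $s>0$, vanishing theorems show that $\cF$ is acyclic whenever the Koszul complex is (see 4.2 and 4.4).
\item[(iv)] Letting $s\to0$ produces harmonic forms with flat unitary coefficients (see 3.3). The topological hypotheses exclude such forms (see 2.2 and 2.3).
\end{enumerate}

\section{From homotopy tori to one-forms without zeros}

Manifolds are assumed connected, except for coverings and resolutions which occur in the proofs.

\subsection{K\"ahler homotopy tori}
Let $X$ be a compact K\"ahler manifold homotopy equivalent to a torus. Baues and Cort\'es \cite[Lemma 8 and Theorem 5]{BC} observe that the K\"ahler class of $X$ is pulled back from the Albanese torus, which is the classifying space of $\pi_1(X)$. A positive-dimensional fibre of the Albanese map would therefore have volume zero. So the map is finite and, having degree one, biholomorphic.

The principle is that \emph{a K\"ahler class which comes from the fundamental group makes every subvariety visible to the fundamental group}. We apply this principle to critical loci instead of fibres. The subvariety will be the support of the sheaf $\cF$, and its volume enters as the leading coefficient of an index.

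\subsection{A conjecture of Kotschick}
By Tischler's theorem \cite{Ti}, a closed manifold fibres over the circle if and only if it has a closed real one-form without zeros. Kotschick \cite[Question 15]{Ko} asked whether a compact K\"ahler manifold which fibres over the circle has a holomorphic one-form without zeros. The affirmative answer became known as his conjecture. It was proved for surfaces \cite{Ko,Sr} and for threefolds \cite{HS,Pi}. Results in higher dimensions, based on the Albanese map, are in \cite{DHL,SY}.

The conjecture was disproved by Schreieder and Wang \cite{SW}, building on \cite{CK}. The joint paper \cite{CKSW} contains a counterexample of dimension five, which is obtained by blowing up and contains rational curves. That paper asks whether the conjecture survives for varieties with nef canonical class, and whether a variety of general type can fibre over the circle. We answer both questions for symplectically aspherical manifolds.

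\subsection{A conjecture of Fern\'andez de Bobadilla and Koll\'ar}
A proper holomorphic map $f:X\to B$ is a \emph{homotopy fibre bundle} if $B$ is covered by open sets $B'$ such that $f^{-1}(b)\hookrightarrow f^{-1}(B')$ is a homotopy equivalence for all $b\in B'$. It was conjectured in \cite[Conjecture 3]{FK} that such a map of smooth varieties is a differentiable fibre bundle. A related question of Koll\'ar and Pardon \cite[Question 26]{KP} was studied in homological form in \cite{LMW}.

The expectation is correct for isolated critical points and for threefolds over a curve, but it fails in dimension five, see \cite{CKSW}. Thus the hypothesis on $\pi_2$ in Theorems A and B cannot be dropped. Nor can homotopy be replaced by homology in Theorem B: there is a singular $\bbZ$-homology fibre bundle with smooth total space whose general fibre is a bielliptic surface \cite{CK,CKSW}.

\subsection{Symplectic asphericity and Novikov homology}
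A K\"ahler form vanishes on $\pi_2$ if and only if its lift to the universal covering is exact. The condition passes to complex submanifolds, so it is much weaker than asphericity. See \cite{DDJ} for examples.

Let $\Gamma=\pi_1(X)$ and $u\in H^1(X,\bbR)$. The Novikov ring consists of the formal sums $\sum a_\gamma\gamma$, $a_\gamma\in\bbZ$, which have only finitely many terms with $u(\gamma)<c$, for each $c$. The homology of $X$ with coefficients in this ring is the \emph{Novikov homology} of $(X,u)$. It vanishes if $u$ is represented by a closed form without zeros \cite{Fa}. For aspherical $X$, by a theorem of Sikorav, it vanishes in degrees $\le j$ exactly when $u$ belongs to the Bieri--Neumann--Strebel--Renz invariant $\Sigma^j(\Gamma;\bbZ)$, see \cite{Bi}. Delzant \cite{De} determined $\Sigma^1$ for K\"ahler groups. Llosa Isenrich and Py \cite{LP} studied forms with isolated zeros, and they asked for a description of the higher invariants of aspherical K\"ahler groups.

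\subsection{Sources of the method}
Twisting by small multiples of an exact K\"ahler form is an idea of Gromov \cite{Gr}. The $L^2$ cohomology of coherent sheaves is due to Campana and Demailly \cite{CD} and to Eyssidieux \cite{Ey}. The complexes in section 4 are variants of the relative logarithmic complexes of Steenbrink \cite{St}. Their use to locate the first non-trivial piece of a Hodge filtration is modelled on the work of Saito, Musta\c t\u a--Popa \cite{MP} and Chen--Musta\c t\u a \cite{CM}. The localisation estimates follow Witten \cite{Wi} and Helffer--Sj\"ostrand \cite{HSj}.

\section{Topological detection of zeros}

\subsection{Harmonic forms with unitary coefficients}
Let $(M,\omega)$ be a K\"ahler manifold and $\xi$ a closed holomorphic one-form. A \emph{flat Hilbert bundle} $V$ is the bundle associated with a unitary representation of $\pi_1(M)$ on a Hilbert space of arbitrary dimension. On $V$-valued forms we consider the differentials
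$$\db_t=\db+t\,\xi\wedge,\qquad d_t=d+t(\xi+\bar\xi)\wedge\qquad(t\in\bbR).$$
The K\"ahler identities for the Higgs field $t\xi$, see \cite[\S2]{Si}, give
\begin{equation}\label{kahler}
\Delta_t:=d_td_t^*+d_t^*d_t=2(\db_t\db_t^*+\db_t^*\db_t),
\end{equation}
and they show that $\Delta_t$ commutes with the Lefschetz operators $L$ and $\Lambda$. These identities are local and are checked in flat frames, so they hold for every $V$.

Both of our main results follow from the next theorem.

\begin{thm}\label{harm}
Let $(M,\omega)$ be a symplectically aspherical K\"ahler manifold. Let $\xi\ne0$ be a closed holomorphic one-form whose zero set $Z$ is compact and non-empty, and let $U$ be a relatively compact open neighbourhood of $Z$. Then for every large $t$ there are a flat Hilbert bundle $V_t$ on $M$ and a smooth $V_t$-valued form $\alpha_t$ of pure degree on $U$ such that:
\begin{enumerate}
\item $\db_t\alpha_t=0$ and $\db_t^*\alpha_t=0$;
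\item $\frac12\le\|\alpha_t\|_{L^2(U)}\le1$;
\item for each open neighbourhood $U'$ of $Z$ there is $c>0$ such that $\|\alpha_t\|_{L^2(U\setminus U')}\le e^{-ct}$ for all large $t$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem A}
The implication (a)$\Rightarrow$(b) is clear, and (b)$\Rightarrow$(c) was recalled in 1.4. The last assertion of the theorem follows from the equivalence of (a) and (b), since every real class is the real part of a holomorphic one-form.

Assume (c). The cellular chain complex of the universal covering is finitely generated and free over $\bbZ\Gamma$. Over the Novikov ring it has a contraction in degrees $\le n$. Truncating the matrix entries of this contraction at a high level, we obtain $\bbZ\Gamma$-linear maps $h$ with
$$\partial h+h\partial=1-A\quad\text{in degrees}\le n,$$
where the entries of $A$ involve only elements $\gamma$ with $u(\gamma)\ge1$.

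Let $\rho$ be a unitary representation, and put $\rho_t(\gamma)=e^{-tu(\gamma)}\rho(\gamma)$. On cochains with coefficients in $\rho_t$, the operator induced by $A$ has norm at most $Ce^{-t}$, with $C$ independent of $\rho$. For large $t$, the map $1-A$ is thus invertible and null-homotopic in degrees $\le n$. Hence $H^i(X,\rho_t)=0$ for all $i\le n$ and all $\rho$. After replacing $\xi$ by $\xi/2$ or $-\xi/2$, de Rham's theorem identifies these groups with the cohomology of $d_t$.

Suppose that $\xi$ has a zero, and apply Theorem \ref{harm} with $U=M=X$. By \eqref{kahler} we obtain a form $\alpha\neq0$ with $\Delta_t\alpha=0$. If its degree $j$ exceeds $n$, we replace it by $\Lambda^{j-n}\alpha$, which is non-zero and of degree $2n-j$. As $X$ is compact, $d_t\alpha=0$ and $d_t^*\alpha=0$. So $\alpha=d_t\beta$ for some $\beta$, and $\|\alpha\|^2=\langle\beta,d_t^*\alpha\rangle=0$. This contradiction proves (a). \qed

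\subsection{Proof of Theorem B}
Put $n=\dim X$ and $m=\dim B$. The vanishing of $[\omega]$ on $\pi_2(f^{-1}(b))$ is a locally constant condition on $b$, so it holds for all fibres.

Let $B'$ be as in 1.3. We claim that
\begin{equation}\label{hfb}
f^{-1}(B'')\hookrightarrow f^{-1}(B')\ \text{ is a homotopy equivalence}
\end{equation}
for every contractible open set $B''\subset B'$. This holds for sufficiently small balls around any point $b$, because their preimages deformation retract to $f^{-1}(b)$. So the map $f^{-1}(B'')\to B''\times f^{-1}(B')$ is a weak equivalence over a basis of open subsets of $B''$. By McCord's theorem \cite[Theorem 6]{Mc} it is a weak equivalence, which proves the claim.

\subsubsection*{A function with compact critical set}
Suppose that $f$ is not a submersion. The set
$$S=\{(b,\zeta)\in T^*B:\ \zeta\circ df_p=0\text{ for some }p\in f^{-1}(b)\}$$
is analytic, because $f$ is proper. The Liouville form pulls back to zero on the analytic set of pairs $(p,\zeta)$ with $\zeta\circ df_p=0$. By Sard's theorem, $S$ is therefore isotropic.

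Choose a smooth point $(b_0,\zeta_0)$ of $S$ with $\zeta_0\ne0$. In a chart, choose a quadratic polynomial $w$ with $w(b_0)=0$, $dw(b_0)=\zeta_0$ and generic Hessian. Then $(b_0,\zeta_0)$ is isolated in the intersection of $S$ with the graph of $dw$. Let $M$ be the preimage of a small ball around $b_0$, and put $\xi=d(w\circ f)$. The zero set $Z$ of $\xi$ on $M$ is a non-empty closed subset of $f^{-1}(b_0)$, and $M$ is symplectically aspherical by \eqref{hfb}.

Take real coordinates $(x,y)\in\bbR\times\bbR^{2m-1}$ centred at $b_0$ with $x=2\re w$, and regard them as functions on $M$. Then $d_t=e^{-tx}\,d\,e^{tx}$. For a small $r>0$, apply Theorem \ref{harm} to $U=\{|x|<3r,\ |y|<3r\}$, and write $\alpha=\alpha_t$. Put $W=\{|x|\le2r,\ |y|\le2r\}$.

\subsubsection*{Pointwise estimates}
Let $\chi_0$ have compact support in $U$ and be equal to $1$ near $W$. By \eqref{kahler} and Theorem \ref{harm}, the $L^2$ norms of $d_t(\chi_0\alpha)$ and $d_t^*(\chi_0\alpha)$ are exponentially small in $t$. The forms $\alpha$, $d_t\alpha$ and $d_t^*\alpha$ are annihilated by $\Delta_t$. Elliptic estimates on balls of radius $1/t$ bound their values by $Ct^n$ times their local $L^2$ norms, uniformly in $V_t$. So there is $c_0>0$ such that, for large $t$,
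$$|\alpha|\le Ct^n,\quad |d_t\alpha|+|d_t^*\alpha|\le e^{-c_0t}\ \text{ on }W,\qquad|\alpha|\le e^{-c_0t}\ \text{ on }W\cap\{|y|\ge r\}.$$
Fix $0<\delta<\min(r,c_0/3)$. There is $c_1>0$ such that $|\alpha|\le e^{-c_1t}$ on $W\cap\{|x|\ge\delta/2\}$ for large $t$. Fix $0<\varepsilon<\min(\delta/4,c_1/3)$.

\subsubsection*{The contradiction}
Consider the sets
$$P=\{|x|<\delta,\ |y|<2r\},\quad P_0=P\cap\{x<-\delta+2\varepsilon\},\quad P_1=P\cap\{x\le-\delta+\varepsilon\}.$$
By \eqref{hfb}, the inclusion $P_0\subset P$ is a homotopy equivalence. Hence there is a smooth homotopy, stationary on $P_1$, from the identity of $P$ to a map $\Phi:P\to P_0$. Let $I$ be the associated homotopy operator on $V_t$-valued forms, defined using parallel transport. For $\beta=e^{tx}\alpha$ we have
$$\beta=\Phi^*\beta+dI\beta+Id\beta,\qquad I\beta=0\text{ on }P_1.$$
Choose $\chi:P\to[0,1]$ with compact support and equal to $1$ on $\{|x|\le\delta-\varepsilon,\ |y|\le r\}$. Parallel transport is unitary, so on the support of $\chi$
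$$|\Phi^*\beta|\le Ce^{(-\delta+2\varepsilon-c_1)t},\qquad|Id\beta|\le Ce^{(\delta-c_0)t},\qquad|I\beta|\le Ct^ne^{\delta t}.$$
Pairing with $\chi e^{-tx}\alpha$ and integrating by parts, we get
$$\int\chi|\alpha|^2=\langle\Phi^*\beta+Id\beta,\ \chi e^{-tx}\alpha\rangle+\langle I\beta,\ e^{-tx}(\chi\,d_t^*\alpha-\iota_{\nabla\chi}\alpha)\rangle.$$
The first term is $O(t^ne^{(2\varepsilon-c_1)t}+t^ne^{(2\delta-c_0)t})$. The term containing $d_t^*\alpha$ is $O(t^ne^{(2\delta-c_0)t})$. The support of $\nabla\chi$ is covered by $P_1$, $\{|y|\ge r\}$ and $\{x\ge\delta-\varepsilon\}$. These three sets contribute $0$, $O(t^ne^{(2\delta-c_0)t})$ and $O(t^ne^{(\varepsilon-c_1)t})$, respectively. Thus $\int\chi|\alpha|^2\to0$. Since $\chi=1$ near $Z$, this contradicts (2) and (3) of Theorem \ref{harm}. \qed

\subsection{Consequences}
Theorem A and Sikorav's theorem answer the question of Llosa Isenrich and Py in all degrees from the middle one upwards.

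\begin{corollary}
Let $X$ be a compact aspherical K\"ahler manifold of dimension $n$. For every $j\ge n$, the invariant $\Sigma^j(\pi_1(X);\bbZ)$ consists of the classes $[\re\xi]$ of the holomorphic one-forms $\xi$ without zeros.
\end{corollary}

Next, we obtain the question of Koll\'ar and Pardon for maps to tori.

\begin{corollary}\label{torus}
Let $X$ be a compact symplectically aspherical K\"ahler manifold, and let $f:X\to T=\bbC^m/\Gamma_0$ be a holomorphic map to a complex torus. If $X\times_T\bbC^m$ is homotopy equivalent to a finite complex, then $f$ is a submersion.
\end{corollary}

\begin{proof}
The covering $X\times_T\bbC^m$ has finitely many components, so $f_*\pi_1(X)$ has finite index in $\Gamma_0$. Hence $f^*$ is injective on $H^1(T,\bbR)$. If a free abelian covering of a finite complex is finitely dominated, then the Novikov homology vanishes for every non-zero class which becomes trivial on it \cite{Sz}. By Theorem A, the pull-back of each non-zero holomorphic one-form on $T$ has no zeros. So $df$ is everywhere surjective.
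\end{proof}

For a K\"ahler homotopy torus, Corollary \ref{torus} says that the Albanese map is a covering, and we recover the result recalled in 1.1. Finally, every holomorphic one-form on a projective manifold of general type has a zero \cite{PS}. This gives:

\begin{corollary}
A symplectically aspherical projective manifold of general type does not fibre smoothly over the circle.
\end{corollary}

Our method uses the exactness of $\omega$ on the universal covering in an essential way, and it leaves the following question open. \emph{Do Theorems A and B hold for manifolds whose universal covering has no compact subvarieties of positive dimension?}

It remains to prove Theorem \ref{harm}.

\section{Twisted $L^2$ cohomology}

\subsection{The cohomology functors}
Let $(M,\omega)$ be symplectically aspherical, with universal covering $\pi:\widetilde M\to M$ and deck group $\Gamma$. Write $\pi^*\omega=d\eta$ with $\eta$ real. For $s\in\bbR$, let $L_s$ be the trivial Hermitian line bundle on $\widetilde M$ with connection $d-2\pi is\eta$. It is holomorphic, with Chern form $s\pi^*\omega$. Deck transformations lift to connection-preserving isometries of $L_s$, uniquely up to constants. The lifts generate a twisted group von Neumann algebra $\mathcal N_s$, which is finite and has a canonical trace.

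Let $W$ be a complex manifold with a holomorphic map $\nu:W\to M$, and put $\widetilde W=W\times_M\widetilde M$. To an open set $W'\subset W$ assign the holomorphic sections of $\nu^*L_s$ over its preimage in $\widetilde W$ which are square integrable over each compact subset of $W'$. This defines a sheaf $\cE_s$ on $W$. For a bounded complex $\cG$ on $W$ with coherent cohomology, put
$$H^i_s(\cG)=\mathbb H^i(W,\cG\otimes_{\cO_W}\cE_s).$$
These are $\mathcal N_s$-modules, with the following properties.
\begin{enumerate}
\item[(L1)] The sheaf $\cE_s$ is flat over $\cO_W$, so distinguished triangles give long exact sequences.
\item[(L2)] If $\nu$ is proper, then $H^i_s(\cG)=H^i_s(R\nu_*\cG)$.
\item[(L3)] For a complex of vector bundles, $H_s^*$ is computed by the Dolbeault complex of forms on $\widetilde W$ which, together with their differentials, are square integrable over compact subsets of $W$.
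\end{enumerate}
For $s=0$ see \cite[2.6, 2.7, 3.3, 3.5]{CD} and \cite{Ey}. The underlying statements about sheaves are local over $M$, where $\cE_s\cong\cE_0$. So they hold for all $s$.

\subsection{Non-vanishing and vanishing}
The first lemma is our version of the volume argument in 1.1.

\begin{lemma}\label{index}
Let $\cF\ne0$ be a coherent sheaf on $M$ with compact support. Then $H^*_s(\cF)\ne0$ for all but finitely many $s$.
\end{lemma}

\begin{proof}
We use the dimension function on arbitrary $\mathcal N_s$-modules, which is additive in exact sequences \cite[Chapter 6]{Lu}. Put $\chi_s(\cG)=\sum(-1)^i\dim H^i_s(\cG)$. For a vector bundle $\mathcal V$ on a compact manifold $W\to M$, the dimensions are finite and equal to those of the spaces of $L^2$ harmonic forms. The twisted $L^2$ index theorem \cite[\S2.3]{Gr}, \cite{Sc} states that
$$\chi_s(\mathcal V)=\int_W\mathrm{td}(W)\,\mathrm{ch}(\mathcal V)\,e^{s\nu^*\omega}.$$

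Suppose that the support of $\cF$ has dimension $d$. Let $Z_l$ be its $d$-dimensional components, and let $m_l$ be the generic length of $\cF$ along $Z_l$. We show by induction on $d$ that the dimensions are finite and that $\chi_s(\cF)$ is a polynomial of the form
$$\chi_s(\cF)=\frac{s^d}{d!}\sum_lm_l\int_{Z_l}\omega^d+\text{terms of lower degree}.$$
After filtering $\cF$, we may assume that it is a torsion-free sheaf on an irreducible reduced subvariety. Choose a resolution $\nu:W\to Z_1$ on which $\mathcal V=\nu^*\cF/\mathrm{torsion}$ is locally free. The cone of $\cF\to R\nu_*\mathcal V$ has support of dimension less than $d$. The claim follows from (L1), (L2) and the index formula. Since subvarieties have positive volume, the polynomial is non-zero.
\end{proof}

The next lemma is the $L^2$ form of the logarithmic Akizuki--Nakano theorem with a fractional boundary, compare \cite{EV}.

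\begin{lemma}\label{nakano}
Let $\nu:W\to M$ with $W$ a compact manifold. Let $\Delta=\sum\Delta_l$ be a simple normal crossing divisor and $\mathcal L$ a line bundle on $W$. Suppose that $c_1(\mathcal L)+\sum t_l[\Delta_l]+s\nu^*[\omega]$ is a K\"ahler class for some $t_l\in[0,1]$. Then
$$H^i_s(\Omega^j_W(\log\Delta)\otimes\mathcal L)=0\qquad\text{for }i+j>\dim W.$$
\end{lemma}

\begin{proof}
The K\"ahler cone is open, so we may take $t_l=k_l/m$ with integers $0<k_l<m$. Let $W'$ be the orbifold obtained by taking $m$-th roots along the $\Delta_l$. It carries the orbifold line bundle $\mathcal L'=\mathcal L(\sum t_l\Delta_l)$. A computation in charts $z_l=w_l^m$ shows that the invariant sections of $\Omega^j_{W'}\otimes\mathcal L'$ are the sections of $\Omega^j_W(\log\Delta)\otimes\mathcal L$.

Add a small multiple of $i\partial\db\sum|\sigma_l|^{2/m}$, where $\sigma_l$ defines $\Delta_l$, to a K\"ahler form in the given class. The result is an orbifold K\"ahler form $\omega'$. By the $\partial\db$-lemma, $\mathcal L'$ has a metric for which $\mathcal L'\otimes\nu^*L_s$ has Chern form $\omega'$ on the covering of $W'$. This covering is complete. By the Bochner--Kodaira--Nakano identity, the $\db$-Laplacian on $(j,i)$-forms is at least $2\pi(i+j-\dim W)$. So the $L^2$ Dolbeault cohomology vanishes in the stated range. It equals the group in question, by the argument for (L3) together with averaging in the orbifold charts.
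\end{proof}

We also need the Du Bois complexes $\DB^j_Z$ of a reduced complex space $Z$. See \cite{DuB}, and \cite[\S4]{GN} for the analytic case. They are functorial, have coherent cohomology, and equal $\Omega^j_Z$ if $Z$ is smooth. Let $\nu:W\to Z$ be a projective morphism from a manifold which is an isomorphism outside a closed analytic subset $Z'\subset Z$. Assume that $\Delta=\nu^{-1}(Z')_{\rm red}$ is a simple normal crossing divisor. Then there is a distinguished triangle
\begin{equation}\label{dubois}
R\nu_*\big(\Omega^j_W(\log\Delta)(-\Delta)\big)\to\DB^j_Z\to\DB^j_{Z'}\xrightarrow{+1}.
\end{equation}
Its first arrow, followed by the pull-back $\DB_Z^j\to R\nu_*\Omega^j_W$, is induced by the inclusion of sheaves.

\begin{lemma}\label{gnpp}
Let $Z\subset M$ be a compact analytic subset and $s>0$. Then $H^i_s(\DB^j_Z)=0$ for $i+j>\dim Z$.
\end{lemma}

\begin{proof}
Use \eqref{dubois} for a resolution by blow-ups, with $Z'$ the singular locus. The class $s\nu^*[\omega]-\sum\varepsilon_l[\Delta_l]$ is K\"ahler for suitable small $\varepsilon_l\ge0$. So Lemma \ref{nakano} applies to $\mathcal L=\cO(-\Delta)$ with $t_l=1-\varepsilon_l$. The lemma follows by induction on $\dim Z$.
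\end{proof}

\subsection{From the Koszul complex to harmonic forms}
Let $K=(\Omega_M^\bullet,\xi\wedge)$ be the Koszul complex of $\xi$, placed in degrees $0,\dots,\dim M$. It is exact outside $Z$. The following result is proved in section 4.

\begin{thm}\label{koszul}
Under the assumptions of Theorem \ref{harm}, $H_s^*(K)\ne0$ for all but finitely many $s>0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{harm}]
Fix $t\ge1$. The Koszul complexes of $\xi$ and $t\xi$ are isomorphic. Let $\db_{s,t}$ be the maximal closed extension of $\db+t\xi\wedge$ on the $L_s$-valued $L^2$ forms on $\pi^{-1}(U)$. We write $\db_{s,t}^*$ for its Hilbert space adjoint.

\smallskip\noindent\emph{Step 1: a contraction outside $Z$.}
On $M\setminus Z$ choose a smooth $(1,0)$-vector field $v$ with $\xi(v)=1$. Then $\db_{s,t}\iota_v+\iota_v\db_{s,t}=t+\kappa$, where $\kappa$ is contraction with $\db v$. The bundle map $\kappa$ is nilpotent and commutes with $\db_{s,t}$ and $\iota_v$. So $h=\iota_v(t+\kappa)^{-1}$ satisfies $\db_{s,t}h+h\db_{s,t}=1$. It is independent of $s$, and its norm is $O(1/t)$ on compact subsets of $M\setminus Z$. This has two consequences.

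First, let $\chi$ have compact support in $U$ and be equal to $1$ near $Z$. A locally square integrable cocycle $\beta$ is cohomologous to $\beta-\db_{s,t}((1-\chi)h\beta)$, whose support lies over a compact subset of $U$. By (L3), if the $L^2$ complex over $U$ is exact, then $H_s^*(K)=0$.

Second, let $\beta$ lie in the domains of $\db_{s,t}$ and $\db_{s,t}^*$, and let it vanish over a fixed neighbourhood of $Z$. Pairing $\beta=\db_{s,t}h\beta+h\db_{s,t}\beta$ with $\beta$ gives
\begin{equation}\label{apriori}
t\|\beta\|\le C\big(\|\db_{s,t}\beta\|+\|\db_{s,t}^*\beta\|\big),
\end{equation}
with $C$ independent of $s$ and $t$.

\smallskip\noindent\emph{Step 2: almost harmonic forms.}
By Theorem \ref{koszul} and Step 1, there are $s_k\to0$ such that the Laplacian of $\db_{s_k,t}$ has $0$ in its spectrum. Choose unit vectors $\beta_k$ in its spectral subspaces for $[0,1/k]$. We may assume that they all have the same degree.

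Given $U'$, choose smooth functions $\chi,\psi:M\to[0,1]$ as follows. The function $\chi$ vanishes near $Z$, the function $\psi$ vanishes on the support of $d\chi$, and both are equal to $1$ outside $U'$. Applying \eqref{apriori} to $\beta=\chi e^{ct\psi}\beta_k$ gives
$$t\|\beta\|\le C'\big(e^{ct}k^{-1/2}+1+ct\|\beta\|\big).$$
For $c=1/(2C')$ the last term can be absorbed, and we obtain
\begin{equation}\label{agmon}
\limsup_k\|\beta_k\|_{L^2(U\setminus U')}\le2C'e^{-ct}.
\end{equation}
The constants depend on $U'$ but not on $t$.

\smallskip\noindent\emph{Step 3: the limit.}
Take a good cover $(U_a)$ of $M$, and write $\omega=d\eta_a$ on $U_a$ and $\eta_a-\eta_b=d\phi_{ab}$ on $U_a\cap U_b$. The $L_s$-valued forms upstairs are forms on $M$ with values in a Hilbert bundle with fibre $\ell^2\Gamma$. Over $U_a$ this bundle is trivial, with connection $d-2\pi is\eta_a$. Its transition functions are $e^{2\pi is\phi_{ab}}u^s_{ab}$, where the $u^s_{ab}$ are constant unitary operators. They satisfy the cocycle condition up to scalars which tend to $1$ as $s\to0$.

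Fix a non-principal ultrafilter. The sequences $(u_{ab}^{s_k})_k$ act on the Hilbert ultrapower of $\ell^2\Gamma$ and form a cocycle there. This cocycle defines a flat Hilbert bundle $V_t$.

All powers of the Laplacian have norm at most $1$ on the $\beta_k$. By interior elliptic estimates, the $\beta_k$ and all their derivatives are bounded on compact subsets of $U$, uniformly in $k$. Hence $\alpha_t(p)=[\beta_k(p)]$ is a smooth $V_t$-valued form, whose derivatives are the ultralimits of those of the $\beta_k$. By equicontinuity, its $L^2$ norm on any compact set is the ultralimit of the norms of the $\beta_k$. Since $\db_{s_k,t}\beta_k$ and $\db_{s_k,t}^*\beta_k$ tend to zero, (1) holds. Property (3) follows from \eqref{agmon}, after decreasing $c$. So does (2), on taking $U'$ relatively compact in $U$.
\end{proof}

\section{The Koszul complex of a one-form}

\subsection{A logarithmic resolution}
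Replace $M$ by $M\times\bbC^2$ and $\xi$ by $\xi+z_1dz_1+z_2dz_2$. The new Koszul complex is quasi-isomorphic to the direct image of $K[-2]$ from $M\times\{0\}$. By (L2) we may therefore assume that
$$\dim Z\le n-3,\qquad\text{where }n=\dim M.$$
The local primitives of $\xi$ which vanish on $Z$ glue near $Z$. Since $K$ is exact outside $Z$, we may shrink $M$ to a neighbourhood of $Z$, keeping the restrictions of $\widetilde M$ and $L_s$. So we assume that $\xi=dg$ with $g|_Z=0$. The divisor $D=\{g=0\}$ is reduced, and smooth outside $Z$.

By Hironaka's theorem there is a projective modification $\mu:Y\to M$, a composition of blow-ups with smooth centres over $Z$, with the following properties. The set $\mu^{-1}(Z)$ is a compact divisor $E=\sum E_l$, and
$$\operatorname{div}(g\circ\mu)=N+D',\qquad N=\sum a_lE_l,\quad a_l\ge1,$$
where $D'$ is the strict transform of $D$, and $E+D'$ has simple normal crossings. There is also a real divisor $C=\sum c_lE_l$, with all $c_l>0$, such that $-C$ is $\mu$-ample. We choose the $c_l$ generically. We write $g$ and $\xi$ also for their pull-backs to $Y$, and we put
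$$\vartheta=dg/g,\qquad\cA^j=\Omega^j_Y(\log(E+D')),\qquad\cB^j=\xi\wedge\Omega^{j-1}_Y(\log E)\subset\Omega^j_Y.$$

In suitable local coordinates near $E+D'$, the function $g$ is $x^a$ or $yx^a$. Here $x^a$ defines $N$ and $y$ defines $D'$. One reads off that $\vartheta$ is a nowhere vanishing section of $\cA^1$, that $\xi$ is a nowhere vanishing section of $\Omega^1_Y(\log E)(-N)$, and that $\cB^j=g\,\vartheta\wedge\cA^{j-1}$. The Koszul complex of a nowhere vanishing section is exact. Hence $\cB^j\cong\cA^{j-1}/\vartheta\wedge\cA^{j-2}$ is locally free,
\begin{equation}\label{kernel}
\ker\big(\xi\wedge:\Omega^j_Y(\log E)\to\Omega^{j+1}_Y(\log E)\big)=\cB^j(N),
\end{equation}
and there are exact sequences
\begin{equation}\label{ses}
0\to\cB^j\to g\cA^j\xrightarrow{\ \vartheta\wedge\ }\cB^{j+1}\to0.
\end{equation}
The form $\vartheta$ has residue $a_l\neq0$ along $E_l$, so it splits the residue sequence of $\cA^1|_{E_l}$. Therefore
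\begin{equation}\label{restr}
\cB^j|_{E_l}\cong\Omega^{j-1}_{E_l}(\log\Delta_l),\qquad\Delta_l=(E+D'-E_l)|_{E_l}.
\end{equation}

\subsection{A vanishing theorem on the exceptional divisor}
For $0\le q\le n$ consider the subcomplex of $(\Omega^\bullet_Y,\xi\wedge)$ given by
$$\cY_q=\big[\cO_Y(-E)\to\Omega^1_Y(\log E)(-E)\to\dots\to\Omega^{q-1}_Y(\log E)(-E)\to\cB^q\big]$$
in degrees $0,\dots,q$. In particular $\cY_0=\cB^0=0$.

\begin{lemma}\label{Yvan}
$H^i_s(\cY_q)=0$ for $i>n$ and $s>0$.
\end{lemma}

\begin{proof}
By \eqref{kernel}, the cohomology sheaf of $\cY_q$ in degree $j<q$ is $\cB^j(N-E)/\cB^j(-E)$. In degree $q$ it is $\cB^q/\cB^q(-E)$. It suffices to show that $H^i_s$ of the $j$-th cohomology sheaf vanishes for $i+j>n$.

Choose $\varepsilon>0$ so small that $s\mu^*[\omega]-\varepsilon[C]$ restricts to a K\"ahler class on every $E_l$, and that $\varepsilon c_l<\lambda_0:=1/(2\max a_l)$ for all $l$. For $\lambda\in[0,1]$ put
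$$G_\lambda=\lfloor\lambda N-\varepsilon C\rfloor.$$
These divisors increase with $\lambda$, and $G_0=-E$, $G_{\lambda_0}=0$, $G_1=N-E$. Since the $c_l$ are generic, only one coefficient jumps at a time. By \eqref{restr}, the $j$-th cohomology sheaf thus has a finite filtration with quotients
$$\cB^j(G_\lambda)/\cB^j(G_\lambda-E_l)\cong\Omega^{j-1}_{E_l}(\log\Delta_l)\otimes\cO(G_\lambda),$$
where $\lambda a_l-\varepsilon c_l$ is an integer. For such $\lambda$ write $\lambda N-\varepsilon C=G_\lambda+\sum_{k\ne l}t_kE_k$ with $t_k\in[0,1)$. The divisor $N+D'$ is principal, so on $E_l$
$$[G_\lambda]+\sum_{k\ne l}t_k[E_k]+\lambda[D']+s\mu^*[\omega]=s\mu^*[\omega]-\varepsilon[C].$$
This class is K\"ahler. Lemma \ref{nakano} gives the vanishing for $i+(j-1)>n-1$.
\end{proof}

\subsection{A sheaf on the zero set}
Represent $R\mu_*$ by Dolbeault resolutions with smooth forms, and represent $\Omega^j_M$ by its resolution with currents. The direct image of currents commutes with $\db$ and with exterior multiplication by holomorphic forms on $M$. It thus defines maps of complexes, all denoted by $\tr$, such as $R\mu_*\cY_q\to K$. These preserve the holomorphic degree, and $\tr\circ\mu^*$ is the identity of $\Omega^j_M$.

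Let $K^{\ge q}$ be the subcomplex of $K$ formed by the terms of degree $\ge q$. Since $\xi\wedge\cB^q=0$, we can define
$$T_q=\operatorname{Cone}\big(\tr:R\mu_*\cB^q[-q]\to K^{\ge q}\big).$$
This complex is exact outside $Z$. Moreover, $T_0=K$ is not exact, because $Z\neq\emptyset$.

To analyse $T_q$ we use Spencer complexes. Let $\Theta$ be the tangent sheaf of $M$. For $\mathcal M=\cA$ or $\cB$, let $\Sp_k(\mathcal M)$ be the complex
$$\mathcal M^{n-k}\to\mathcal M^{n-k+1}\otimes\mu^*\Theta\to\dots\to\mathcal M^n\otimes\mu^*\Sym^k\Theta$$
in degrees $-k,\dots,0$. Its differential is $\sum_adz_a\wedge\otimes\,\partial_a$, for local coordinates $z_a$ on $M$.

\begin{theorem*}[Saito]
There are coherent subsheaves $0=F_{-1}\subset F_0\subset F_1\subset\cdots$ of $\Omega^n_M(*D)$ such that $R\mu_*\Sp_k(\cA)\cong F_k/F_{k-1}$ for all $k\ge0$.
\end{theorem*}

The $F_k$ form the Hodge filtration. The theorem expresses the strictness of the direct image of the filtered $\mathcal D$-module $\Omega^n_Y(*(E+D'))$ under the projective morphism $\mu$, computed with its logarithmic resolution. See \cite[2.14 and 3.11]{Sa}, which treats complex manifolds, and the exposition in \cite[\S\S3, 4]{MP}.

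\begin{lemma}\label{pure}
Let $q\le n$ be the largest integer for which $T_q$ is not exact. Then $T_q\cong\cF[-n]$ for a non-zero coherent sheaf $\cF$ supported in $Z$.
\end{lemma}

\begin{proof}
Put $\cC_k=R\mu_*\Sp_k(\cB)$ and $\cC_{-1}=0$. The sequences \eqref{ses} exhibit $\Sp_k(\cA)$ as an extension of $\Sp_{k-1}(\cB)[1]$ by $\Sp_k(\cB)$. By Saito's theorem we obtain triangles
\begin{equation}\label{tri}
\cC_{k-1}\to\cC_k\to F_k/F_{k-1}\xrightarrow{+1}.
\end{equation}

Let $\tau$ be a variable. The elements $\partial_a+\tau\,\partial g/\partial z_a$ form a regular sequence in $\cO_M[\tau]\otimes\Sym\Theta$, with quotient $\cO_M[\tau]$. For $0\le k\le n$ let $\cS_k$ be the following homogeneous part of their Koszul complex. Its term in degree $j-n$ is
$$\bigoplus_{m+r=j-n+k}\Omega^j_M\,\tau^m\otimes\Sym^r\Theta,$$
and its differential is $\tau\xi\wedge+\sum_adz_a\wedge\otimes\,\partial_a$. Thus $\cS_k$ is a resolution of $\Omega^n_M\tau^k\cong\Omega^n_M$.

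Since $\xi\wedge\cB^j=0$, the direct image of currents defines a map $\varphi_k:\cC_k\to\cS_k$ with values in the terms $m=0$. Filter both sides by the symmetric degree $r$. The $r$-th quotient of $\cS_k$ is $K^{\ge n-k+r}[n]\otimes\Sym^r\Theta$. So the cone of $\varphi_k$ has a filtration with quotients
$$T_{n-k+r}[n]\otimes\Sym^r\Theta,\qquad0\le r\le k.$$
Now fix $k=n-q$. By the choice of $q$, we have $\cC_l\cong\Omega^n_M$ for $0\le l<k$, and the cone of $\varphi_k$ is $T_q[n]$.

By \eqref{tri}, the sheaves $F_l/F_{l-1}$ with $l<k$ have projective dimension at most one. The same then holds for $F_{k-1}$. Since $Z$ has codimension at least three, the local cohomology sheaf $\mathcal H^1_Z(F_{k-1})$ vanishes. Also $\mathcal H^0_Z(F_k)=0$, because $F_k\subset\Omega^n_M(*D)$. It follows that $\mathcal H^0_Z(F_k/F_{k-1})=0$.

Using \eqref{tri} once more, we see that $\cC_k$ is a sheaf in degree $0$ with no non-zero sections supported in $Z$. The map $\varphi_k:\cC_k\to\Omega^n_M$ is an isomorphism outside $Z$, and so it is injective. Its cone $T_q[n]$ is therefore the sheaf $\cF=\operatorname{coker}\varphi_k$, which is non-zero by the choice of $q$.
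\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{koszul}]
Take $q$ and $\cF$ as in Lemma \ref{pure}, and let $Q$ be the cone of $\tr:R\mu_*\cY_q\to K$. Separating the holomorphic degrees $\ge q$ from the others gives a triangle
$$\cF[-n]\to Q\to Q'\xrightarrow{+1}.$$
The complex $Q'$ has a finite filtration whose quotients are the cones of
$$\tr:R\mu_*\big(\Omega^j_Y(\log E)(-E)\big)\to\Omega^j_M,\qquad0\le j<q,$$
shifted by $[-j]$. As $\tr\circ\mu^*$ is the identity, this map is the first arrow of \eqref{dubois} for the pair $(M,Z)$. So the quotients are the complexes $\DB^j_Z[-j]$. Since $\dim Z\le n-3$, Lemma \ref{gnpp} gives
$$H^i_s(Q')=0\qquad\text{for }i\ge n-1,\ s>0.$$

Suppose that $s>0$ and $H^*_s(K)=0$. By (L2) and Lemma \ref{Yvan}, we have $H^i_s(Q)=H^{i+1}_s(\cY_q)=0$ for $i\ge n$. The exact sequences
$$H^{n+i-1}_s(Q')\to H^i_s(\cF)\to H^{n+i}_s(Q)$$
then show that $H^i_s(\cF)=0$ for all $i\ge0$. By Lemma \ref{index}, this can happen for only finitely many $s$.
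\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} O. Baues, V. Cort\'es, \emph{Aspherical K\"ahler manifolds with solvable fundamental group}, arXiv:math/0601616.

\bibitem{Bi} R. Bieri, \emph{Deficiency and the geometric invariants of a group} (with an appendix by P. Schweitzer), J. Pure Appl. Algebra 208 (2007).

\bibitem{CD} F. Campana, J.-P. Demailly, \emph{Cohomologie $L^p$ sur les rev\^etements d'une vari\'et\'e complexe compacte}, Ark. Mat. 39 (2001). Numbering as in arXiv:math/0002074.

\bibitem{CM} Q. Chen, M. Musta\c t\u a, \emph{A birational description of the minimal exponent}, arXiv:2502.07233.

\bibitem{CK} M. Corr\^ea, J. Koll\'ar, \emph{Homology fiber bundles of varieties, that are not topological fiber bundles}, arXiv:2607.05603.

\bibitem{CKSW} M. Corr\^ea, J. Koll\'ar, S. Schreieder, B. Wang, \emph{Invisible singularities in complex algebraic geometry}, arXiv:2608.10973.

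\bibitem{De} T. Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. 348 (2010).

\bibitem{DDJ} L. F. Di Cerbo, A. Dranishnikov, E. Jauhari, \emph{Symplectically aspherical K\"ahler manifolds, scalar curvature, and the fundamental group}, arXiv:2607.05170.

\bibitem{DuB} Ph. Du Bois, \emph{Complexe de de Rham filtr\'e d'une vari\'et\'e singuli\`ere}, Bull. Soc. Math. France 109 (1981).

\bibitem{DHL} Y. Dutta, F. Hao, Y. Liu, \emph{Generic vanishing, 1-forms, and topology of Albanese maps}, Math. Z. 307 (2024).

\bibitem{EV} H. Esnault, E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.

\bibitem{Ey} Ph. Eyssidieux, \emph{Invariants de von Neumann des faisceaux analytiques coh\'erents}, Math. Ann. 317 (2000).

\bibitem{Fa} M. Farber, \emph{Topology of closed one-forms}, Math. Surveys Monogr. 108, AMS, 2004.

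\bibitem{FK} J. Fern\'andez de Bobadilla, J. Koll\'ar, \emph{Homotopically trivial deformations}, J. Singul. 5 (2012).

\bibitem{Gr} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991).

\bibitem{GN} F. Guill\'en, V. Navarro Aznar, \emph{Un crit\`ere d'extension des foncteurs d\'efinis sur les sch\'emas lisses}, Publ. Math. IH\'ES 95 (2002).

\bibitem{HS} F. Hao, S. Schreieder, \emph{Holomorphic one-forms without zeros on threefolds}, Geom. Topol. 25 (2021).

\bibitem{HSj} B. Helffer, J. Sj\"ostrand, \emph{Puits multiples en m\'ecanique semi-classique IV}, Comm. Partial Differential Equations 10 (1985).

\bibitem{KP} J. Koll\'ar, J. Pardon, \emph{Algebraic varieties with semialgebraic universal cover}, J. Topol. 5 (2012).

\bibitem{Ko} D. Kotschick, \emph{Holomorphic one-forms, fibrations over the circle, and characteristic numbers of K\"ahler manifolds}, Math. Proc. Cambridge Philos. Soc. 172 (2022).

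\bibitem{LMW} Y. Liu, L. Maxim, B. Wang, \emph{Aspherical manifolds, Mellin transformation and a question of Bobadilla--Koll\'ar}, arXiv:2006.09295.

\bibitem{LP} C. Llosa Isenrich, P. Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, arXiv:2204.05788.

\bibitem{Lu} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{Mc} M. C. McCord, \emph{Singular homology groups and homotopy groups of finite topological spaces}, Duke Math. J. 33 (1966).

\bibitem{MP} M. Musta\c t\u a, M. Popa, \emph{Hodge ideals}, Mem. Amer. Math. Soc. 262 (2019).

\bibitem{Pi} S. Pietig, \emph{Holomorphic 1-forms without zeros on K\"ahler threefolds}, arXiv:2506.22067.

\bibitem{PS} M. Popa, C. Schnell, \emph{Kodaira dimension and zeros of holomorphic one-forms}, Ann. of Math. 179 (2014).

\bibitem{Sa} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

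\bibitem{Sc} T. Schick, \emph{$L^2$-index theorems, $KK$-theory, and connections}, New York J. Math. 11 (2005).

\bibitem{Sr} S. Schreieder, \emph{Zeros of holomorphic one-forms and topology of K\"ahler manifolds}, arXiv:1906.07598.

\bibitem{SW} S. Schreieder, B. Wang, \emph{Zeros of one-forms and the topology of algebraic maps}, arXiv:2607.15102.

\bibitem{SY} S. Schreieder, R. Yang, \emph{Zeros of one-forms and homologically trivial fibrations}, Michigan Math. J. (2025).

\bibitem{Sz} D. Sch\"utz, \emph{Finite domination, Novikov homology and nonsingular closed 1-forms}, Math. Z. 252 (2006).

\bibitem{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem{St} J. Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem{Ti} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970).

\bibitem{Wi} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. 17 (1982).

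\end{thebibliography}

\end{document}
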